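\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Hc}{\mathcal H^1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\begin{document}
\title{\bf The line energy of a thin martensitic film}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A martensitic film of thickness $h$ containing several phases stores an energy of order $h$ per unit volume. We compute the $\Gamma$-limit at this order, starting from three-dimensional, frame-indifferent nonlinear elasticity. The result covers two strongly incompatible wells without interfacial energy, and two arbitrary wells with an interfacial length proportional to $h$. The limit deformations are short maps, and the limit energy is an integral along the phase boundaries whose density depends only on their direction and on their stretch. Recovery sequences are obtained by repeating a well chosen slice of an optimal profile. The copies are joined by means of an origami extension theorem for arbitrary $1$-Lipschitz curves.\\

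\noindent{\bf MSC 2020: }74K35, 74N15, 49J45, 74B20.
\end{abstract}

\section{Introduction}

\noindent In the theory of Ball and James \cite{BJ}, a crystal that undergoes a martensitic transformation is described by an energy density $W$ vanishing on a finite union of wells $SO(3)U_i$. Bhattacharya and James \cite{BhJ} observed that a thin film admits many more phase boundaries than a bulk specimen, since two phases only have to match along a line. The energy per unit volume of such a boundary tends to zero with the thickness $h$. It is therefore not seen by the membrane theories of \cite{LDR,Shu}.

Chaudhuri and M\"uller \cite{CM2} found the order of this energy. For two strongly incompatible wells it is $h$, between the membrane and the bending regimes. The natural next problem is to find the $\Gamma$-limit of the energy divided by $h$. Hornung \cite{H} solved it in linearized elasticity, where the limit configurations are laminates. Galv\~ao-Sousa and Millot \cite{GM} treated films with a second gradient term, but for densities that vanish at two matrices, which excludes frame indifference. Sharp interface limits for bulk bodies are studied in \cite{CFL,CS,DF,DDFS}. To our knowledge, the problem for films has remained open in the nonlinear frame-indifferent setting of \cite{BhJ,CM2}. We solve it in Theorem \ref{main}.

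The answer differs from the linearized one. By the work of Conti and Maggi \cite{CMa}, a sheet can crumple at a cost much smaller than $h$. Thus the limit deformation is merely a short map in each phase, and any partition of finite perimeter can occur. This is also the source of the difficulty. A sequence of low energy is close to no rigid motion, even far from the phase boundary, and the gluing arguments of \cite{CS,DF,H} rest on such closeness.

Our scheme resembles the proof of the rescaled Jump Transfer Theorem of Babadjian \cite{Ba}. He undoes the scaling, fills a large body with periodic copies of the film, and finds by averaging one slice on which all the error terms are small together. We use similar operations in the opposite order. We undo the scaling, select by averaging a slice of an optimal sequence, and repeat it along the phase boundary. Like \cite{Ba}, we also truncate deformations by $1$-Lipschitz maps of the target space. In \cite{Ba} the discontinuities between the copies are harmless. Here they have to be closed at a negligible cost.

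This is the purpose of Theorem \ref{half}. It extends any $1$-Lipschitz curve to a piecewise isometry of a half-plane, with a bounded number of creases in each Whitney disc. Origami with self-similar refinement at the boundary appear in \cite{DMP}, branched folding patterns for compressed edges in \cite{BCDM}, and one-sided $C^1$ isometric extensions in \cite{HW}. Our curves are rough and may be taut, so that there is no slack to work with. We subdivide them according to the proper time of their graph in Minkowski space, and fill the resulting cells by Brehm's theorem \cite{Br}. The description of $1$-Lipschitz graphs by an indefinite quadratic form is classical; see \cite{Mi}.

Our assumptions allow any number of wells, provided that their planar metrics are simultaneously diagonalizable. This is no restriction for two wells. We do not treat three or more wells without this property.

Throughout, $A\lesssim B$ means $A\le CB$, with a constant whose dependence is indicated in each statement or proof. For an open set $O\subset\R^2$ we write $\delta_O:=\dist(\cdot,\partial O)$. A \emph{Whitney family} of $O$ consists of the maximal dyadic squares $Q\subset O$ of side $\ell(Q)\le c_0\dist(Q,\partial O)$, for a small constant $c_0$. We refer to \cite{AFP} for $BV$ functions and rectifiable sets.

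\section{Formulation of the problem}

\subsection{The physical configuration}

\noindent{\bf Reference configuration: }Let $\omega\subset\R^2$ be a bounded Lipschitz domain and $I:=(-1/2,1/2)$. The film occupies $\omega\times hI$, and its energy is the integral of $W(\nabla Y)+\sigma h^2|\nabla^2Y|^2$, where $Y$ is the deformation and $\sigma\ge0$ is fixed.\\

\noindent{\bf Wells: }Let $K_i:=SO(3)U_i$, $1\le i\le m$, be disjoint wells with $\det U_i>0$, and let $K$ be their union. Each phase induces on $\R^2$ a scalar product $g_i$, with norm $|\xi|_i:=|U_i(\xi,0)|$. For $D\subset\R^2$ we set
$$\F(y;D):=\int_{D\times I}W(\nabla y)+\sigma|\nabla^2y|^2\,dx .$$
We make three assumptions.
\begin{itemize}
\item[(H1)] $W(RF)=W(F)$ for $R\in SO(3)$, $\sqrt W$ is Lipschitz, $W=0$ on $K$, and $W\ge c\dist^2(\cdot,K)$ for some $c>0$.
\item[(H2)] For every bounded Lipschitz domain $D\subset \R^2$,
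\begin{equation}\label{rig}
\min_{F\in K}\int_{D\times I}|\nabla y-F|^2\,dx\le C_D\,\F(y;D)\quad\text{for all }y.
\end{equation}
\item[(H3)] Some basis of $\R^2$ is orthogonal for all of $g_1,\dots,g_m$.
\end{itemize}
If $\sigma>0$, (H2) follows from Poincar\'e's inequality, whatever the wells. If $\sigma=0$, it holds for two wells that are strongly incompatible in the sense of Matos \cite{CM1,DS}, which is the setting of \cite{CM2}. Assumption (H3) always holds for $m=2$. It also holds for the austenite and the three tetragonal variants in a $(001)$ film.

\subsection{The rescaled configuration}

\noindent Set $\Omega:=\omega\times I$, $u(x_\alpha,x_3):=Y(x_\alpha,hx_3)$ and $\nabla_h:=(\nabla_\alpha|h^{-1}\partial_3)$. The energy divided by $h^2$ is $E_h(u):=E_h(u;\omega)$, where
$$E_h(u;A):=\frac1h\int_{A\times I}W(\nabla_hu)+\sigma h^2|\nabla_h^2u|^2\,dx .$$
It is defined on $H^1(\Omega;\R^3)$ if $\sigma=0$ and on $H^2(\Omega;\R^3)$ otherwise. We often undo the scaling by passing to the film of unit thickness $y(x):=h^{-1}u(hx_\alpha,x_3)$. Then
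\begin{equation}\label{undo}
E_h(u;A)=h\,\F(y;A/h).
\end{equation}

\noindent{\bf Limit configurations: }We write $u_h\to(u,\chi)$ if $u_h\to u$ in $L^2$ and the index of the well closest to $\nabla_hu_h$ converges to $\chi$ in $L^1$. A pair is \emph{admissible} if $u\in W^{1,\infty}(\omega;\R^3)$, $\chi\in BV(\omega;\{1,\dots,m\})$ and
\begin{equation}\label{short}
|\nabla u(x)\xi|\le|\xi|_{\chi(x)}\quad\text{for a.e. }x\in\omega\text{ and all }\xi\in\R^2.
\end{equation}

\noindent{\bf Line energy: }Given a unit vector $\nu$, let $\tau:=\nu^\perp$ and let $Q_\nu$ be the unit square centered at $0$ with sides parallel to $\nu$ and $\tau$. Let $\chi^{ij}_\nu$ be equal to $i$ on $\{x\cdot\nu>0\}$ and to $j$ elsewhere. For $i\ne j$ and $0\le r\le\min\{|\tau|_i,|\tau|_j\}$, define
\begin{align*}
\kappa_{ij}(\nu,r):=\inf\big\{\liminf_kE_{h_k}(u_k;Q_\nu):\ &h_k\to0,\ u_k\to(u,\chi^{ij}_\nu)\text{ on }Q_\nu,\\
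&u(s\tau)=sa\text{ for some }a\in\R^3\text{ with }|a|\ge r\big\}.
\end{align*}
For an admissible pair we set
$$E_0(u,\chi):=\int_{J_\chi}\kappa_{\chi^+\chi^-}(\nu_\chi,|\partial_\tau u|)\,d\Hc ,$$
where $\partial_\tau u$ is the tangential derivative of $u$ along the jump set $J_\chi$. For any other pair, $E_0:=+\infty$.

\begin{thm}\label{main}
Assume (H1)--(H3). The functions $\kappa_{ij}$ are lower semicontinuous and bounded between two positive constants. Along any sequence $h\to0$:
\begin{itemize}
\item if $u_h\to(u,\chi)$, then $\liminf E_h(u_h)\ge E_0(u,\chi)$;
\item for every admissible pair there exist $u_h\to(u,\chi)$ with $E_h(u_h)\to E_0(u,\chi)$.
\end{itemize}
In particular, $E_h$ $\Gamma$-converges in $L^2(\Omega;\R^3)$ to $u\mapsto\min_\chi E_0(u,\chi)$.
\end{thm}

Phase boundaries of every direction thus have finite energy, and the angle at which the film is folded along them does not enter the limit. The last assertion follows from the other two and from the next lemma, whose argument is that of \cite{CM2}.

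\begin{lemma}\label{comp}
If $E_h(u_h)$ is bounded then, up to translations and a subsequence, $u_h\to(u,\chi)$ for an admissible pair, and $\Hc(J_\chi)\lesssim\liminf E_h(u_h)$.
\end{lemma}

\begin{proof}
Undo the scaling and choose by \eqref{rig} a matrix $F_q\in K$ for each unit lattice square $q\subset\omega/h$. For adjacent squares, \eqref{rig} on their union gives $|F_q-F_{q'}|^2\lesssim\F(y;q\cup q')$. Hence the number of edges that separate different wells is at most $CE_h/h$. After scaling back, the index of the well of $F_q$ has variation at most $CE_h$ on compact subsets of $\omega$, and $\nabla_hu_h-F_q\to0$ in $L^2_{\rm loc}$. This gives $\chi$. Since $\nabla_hu_h$ is bounded in $L^2$, $u_h$ converges weakly in $H^1$ to a map independent of $x_3$. The convex constraint \eqref{short} passes to the limit.
\end{proof}

\section{The lower bound}

\noindent Lemma \ref{comp} shows that $\kappa_{ij}\ge c>0$. The limits $u$ in the definition of $\kappa_{ij}$ are equi-Lipschitz, so a diagonal argument shows that the infimum is attained when it is finite. If $(\nu_k,r_k)\to(\nu,r)$, the same argument on a square $\rho Q_\nu$ with $\rho<1$ gives $\rho\,\kappa_{ij}(\nu,r)\le\liminf\kappa_{ij}(\nu_k,r_k)$. So $\kappa_{ij}$ is lower semicontinuous. Its boundedness is proved in Remark \ref{finite}.

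\begin{lemma}\label{lower}
If $u_h\to(u,\chi)$ with bounded energy, then every weak-$*$ limit $\mu$ of the measures $E_h(u_h;\cdot)$ satisfies $\mu\ge\kappa_{\chi^+\chi^-}(\nu_\chi,|\partial_\tau u|)\,\Hc_{\lfloor J_\chi}$.
\end{lemma}

\begin{proof}
We use the blow-up method of \cite{FM}. At $\Hc$-a.e. $x_0\in J_\chi$, the following facts hold. The ratio $\mu(x_0+\rho \overline Q_\nu)/\rho$ converges to the density of $\mu$ with respect to $\Hc_{\lfloor J_\chi}$. The blow-ups of $\chi$ converge to some $\chi^{ij}_\nu$. The map $s\mapsto u(x_0+s\tau)$ has at $0$ the derivative $a=\partial_\tau u(x_0)$; see \cite[Theorem 2.90]{AFP}.

Along a sequence $\rho\to0$, the maps $(u(x_0+\rho\,\cdot)-u(x_0))/\rho$ converge uniformly to a map equal to $sa$ at $s\tau$. It satisfies \eqref{short} with $\chi^{ij}_\nu$, so $|a|\le\min\{|\tau|_i,|\tau|_j\}$. The corresponding rescaling of $u_h$ is a film of thickness $h/\rho$, whose energy in $Q_\nu$ is $E_h(u_h;x_0+\rho Q_\nu)/\rho$. A diagonal sequence is a competitor for $\kappa_{ij}(\nu,|a|)$.
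\end{proof}

This proves the first assertion of Theorem \ref{main}. Since $\kappa_{ij}(\nu,\cdot)$ is nondecreasing, it also shows that every optimal sequence for $\kappa=\kappa_{ij}(\nu,r)$ satisfies
\begin{equation}\label{equi}
E_{h_k}(u_k;\cdot)\overset{*}{\rightharpoonup}\kappa\,\Hc_{\lfloor Q_\nu\cap\R\tau}.
\end{equation}

\section{A few tools}

\noindent In this section the plane carries one scalar product, which will later be one of the $g_i$. We write $(x_1,x_2)$ for orthonormal coordinates.

\subsection{Foldings}

\begin{defi}{\rm
A continuous map from a convex planar set into $\R^3$ is an \emph{$N$-fold} if there are at most $N$ lines such that the map is an affine isometry on each component of their complement. A map on an open set $O$ is a \emph{folding of order $N$} if it is an $N$-fold on each disc $B(x,\delta_O(x)/2)$.}
\end{defi}

An $N$-fold is $1$-Lipschitz. If a $1$-Lipschitz map agrees with an affine isometry at the vertices of a segment or of a convex polygon, then it agrees with it on the whole set. We use this fact without further mention.

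The next lemma is Brehm's theorem \cite{Br}; see also \cite{AT,PY}. We recall the proof in order to count the creases.

\begin{lemma}\label{brehm}
A $1$-Lipschitz map from a set of $n$ points of a disc into $\R^3$ extends to an $N(n)$-fold of that disc.
\end{lemma}

\begin{proof}
After a scaling and translations, the disc is the unit disc and the values lie in a ball of radius $2$ centered at $0$. On $P:=[-6,6]^2$, start from the map $F(x):=(\dist(x_1,2\Z),\dist(x_2,2\Z),0)$. We impose the conditions one at a time, without changing $F$ on $\partial P$.

Let the next condition be $p\mapsto z$, with $F(p)\ne z$, and set
$$D:=\{x\in P:|F(x)-z|>|x-p|\}.$$
This open set stays away from $\partial P$ and contains none of the previous points. It is star-shaped with respect to $p$, because $F$ is $1$-Lipschitz. The function $|F(x)-z|^2-|x-p|^2$ is affine on each piece of $F$. Hence $\partial D$ consists of at most one segment $[a,a']$ for each piece. The triangles $paa'$ cover $\overline D$ and are congruent to the triangles $zF(a)F(a')$.

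Redefine $F$ on $\overline D$ by $p+s(a-p)\mapsto z+s(F(a)-z)$, for $a\in\partial D$ and $0\le s\le1$. If two points of $\partial D$ lie on the same ray from $p$, the two definitions agree, by the equality case of the triangle inequality. We have added at most three lines for each piece.
\end{proof}

\subsection{Extension of curves}

\begin{thm}\label{half}
Let $\varepsilon>0$, and let $\gamma:\R\to\R^3$ be $1$-Lipschitz and constant on each component of the complement of a compact interval. There is a folding $f$ of $\{x_2>0\}$, whose order depends only on $\varepsilon$, such that
$$|f(x_1,x_2)-\gamma(x_1)|\le\varepsilon x_2 .$$
Moreover, for all $w$ in an unbounded set that depends only on $\varepsilon$:
\begin{itemize}
\item[(i)] $|f(s,w)-\gamma(s')|^2\le|s-s'|^2+w^2/2$ for all $s,s'$;
\item[(ii)] if $|\gamma(s)-\gamma(s')|^2>|s-s'|^2-1$, the polygon $f(\cdot,w)$ has at most $7$ corners between $s$ and $s'$.
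\end{itemize}
\end{thm}

\begin{proof}
{\bf Step 1. }On $\R\times\R^3$ let $q(s,z):=s^2-|z|^2$, with bilinear form $\langle\cdot,\cdot\rangle$. Write $X\preceq X'$ if $X'-X$ belongs to the future cone $\{s\ge|z|\}$. The graph $\Gamma$ of $\gamma$ is totally ordered by this relation. For $A\preceq B$, the \emph{diamond} $J(A,B)$ is the set $\{A\preceq X\preceq B\}$, and its \emph{size} is $\sqrt{q(B-A)}$. We recall that the size is superadditive along ordered chains. In a diamond of size $\rho>0$, any two points satisfy $q(X-X')\ge-\rho^2$. This is seen in a Lorentz frame in which $B-A=(\rho,0)$.

Let $J(A,B)$ and $J(A',B')$ have their tips on $\Gamma$ and sizes in $(0,\rho]$. We claim that
\begin{equation}\label{near}
q(X'-X)\ge-3\rho^2\quad\text{for all }X\in J(A,B),\ X'\in J(A',B').
\end{equation}
This is clear if the two arcs of $\Gamma$ are disjoint or nested. Otherwise we may assume $A\preceq A'\preceq B\preceq B'$, and
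$$q(X'-X)=q(A'-X)+q(X'-B)-q(B-A')+2\langle B-X,X'-A'\rangle .$$
Each of the first three terms is at least $-\rho^2$. The last one is nonnegative, since both vectors lie in the future cone.\\

{\bf Step 2. }For $k\in\Z$, choose an increasing sequence $(P^k_j)_{j\in\Z}$ on $\Gamma$ such that each $J^k_j:=J(P^k_j,P^k_{j+1})$ has size $2^k$. This is possible by continuity, because $\gamma$ is eventually constant. Consecutive abscissae differ by at least $2^k$. An arc $[P^{k+1}_j,P^{k+1}_{j+1}]$ contains at most three points $P^k_i$, and at least one in its interior.

For each diamond let $T:=P^k_{j+1}-P^k_j$, and choose $n,n^*$, orthogonal to $T$ and to each other, with $q(n)=q(n^*)=-1$. Join $P^k_j$ to $P^k_{j+1}$ by four null steps, equal alternately to $(T\pm2^kn^*)/4$. This path lies in $J^k_j$, passes through its center $C$, and is contained in $C+n^\perp$. The union $\Gamma_k$ of these paths is the graph of a polygon $\gamma_k$ of unit speed. Note that $C+sn\in J^k_j$ for $0\le s\le2^{k-1}$.\\

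{\bf Step 3. }Let $\rho:=2^k$. We construct a piecewise isometry of the layer $\R\times[0,8\rho]$, equal to $\gamma_k$ at the bottom and to $\gamma_{k+1}$ at the top. We describe maps by their graphs, whose points are written $(X,x_2)$ with $X=(x_1,z)$. A set is the graph of a $1$-Lipschitz map if and only if any two of its points are \emph{compatible}, that is,
$$q(X-X')+(x_2-x_2')^2\ge0 .$$

For each $j\in3\Z$ we build a cut across the layer. Let $P^k_i$ be the last point of level $k$ with $P^k_i\preceq P^{k+1}_j$. Let $(C,n)$ be the center and the vector attached to $J^k_{i-1}$, and $(C',n')$ those attached to $J^{k+1}_j$. With $s(x_2):=\dist(x_2,\rho\Z)$, the cut has three parts.
\begin{itemize}
\item The \emph{lower part} consists of the points $(C+s(x_2)n,x_2)$ for $0\le x_2\le4\rho$.
\item The \emph{middle part} lies at height $4\rho$. It follows $\Gamma_k$ from $C$ to $P^k_i$, goes to $P^{k+1}_j$ by at most two future null steps, and follows $\Gamma_{k+1}$ up to $C'$.
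\item The \emph{upper part} consists of the points $(C'+s(x_2)n',x_2)$ for $4\rho\le x_2\le8\rho$.
\end{itemize}
Each segment of the cut is null, hence is the graph of an isometry. Each point of the cut lies in a diamond of level $k$ or $k+1$.

We check that the cuts, $\Gamma_k\times\{0\}$ and $\Gamma_{k+1}\times\{8\rho\}$ form a compatible set. Two points whose heights differ by at least $4\rho$ are compatible by \eqref{near}, as $16\rho^2\ge3(2\rho)^2$. Two points on different cuts are ordered by $\preceq$, because there are at least two points of level $k$ between $P^{k+1}_{j+1}$ and $P^{k+1}_{j+3}$. The lower part of a cut precedes its upper part, and each part is compatible with itself.

It remains to compare a point $(C+sn,x_2)$ of the lower part with a point $(X,x_2')$ of the bottom curve or of the middle part; the upper part is symmetric. If $X$ is on the path of Step 2 in $J^k_{i-1}$, then
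$$q(X-C-sn)=q(X-C)-s^2\ge-s^2\ge-(x_2-x_2')^2 .$$
Otherwise a tip of $J^k_{i-1}$ lies between $X$ and $C+sn$ for the order $\preceq$.

The projections of the cuts onto the plane are disjoint simple arcs. They divide the layer into polygons with a universally bounded number of vertices. In each polygon, apply Lemma \ref{brehm} to the values prescribed at the vertices. The extensions take the prescribed values on all the edges, so they fit together. An interval of length $R\rho$, $R\ge1$, meets the $x_1$-projections of at most $CR$ polygons.\\

{\bf Step 4. }Let $\Lambda$ be a large odd integer and $w_k:=8\Lambda2^k$. Fill the strip $\{w_k\le x_2\le w_{k+1}\}$ with $\Lambda$ copies of the layer, each being the mirror image of the previous one. This defines a folding $f$, of order depending only on $\Lambda$, with $f(\cdot,w_k)=\gamma_k$. By \eqref{near},
$$|\gamma_k(s)-\gamma(s')|^2\le|s-s'|^2+3\cdot4^k .$$
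This gives (i) for $w=w_k$. It also gives $|f-\gamma|\lesssim2^k\lesssim x_2/\Lambda$ in the strip. Finally, if $k\ge0$, an interval as in (ii) contains at most one point $P^k_j$, hence at most $7$ corners of $\gamma_k$.
\end{proof}

We now combine such extensions with strictly short maps. Let $\Sigma$ be a finite union of segments of a line. Let $\pi$ be the orthogonal projection onto this line, and $x_2$ the signed distance to it. Define the truncated cones
$$Z(\alpha,H):=\{x:\ \dist(x,\Sigma)<\alpha x_2,\ x_2<H\}.$$
Given $1<\alpha_0<\alpha_1$ and $H>0$, we set $Z_0:=Z(\alpha_0,H)$ and $Z_1:=Z(\alpha_1,2H)$.

\begin{proposition}\label{dir}
Given $\alpha_0,\alpha_1$ and $c,t\in(0,1)$, there are $\varepsilon>0$ and $N$ with the following property. Let $O$ be a bounded open set with $\Sigma\subset\partial O$, $Z_1\subset O$ and $\delta_O\ge cx_2$ on $Z_1$. Let $\gamma$ be a curve on the line as in Theorem \ref{half}. Let $v$ be locally $(1-t)$-Lipschitz on $O\setminus\overline Z_0$, with
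$$|v-\gamma\circ\pi|\le\varepsilon\delta_O\quad\text{on }Z_1\setminus\overline Z_0 .$$
Then there is a folding $f$ of $O$, of order $N$, which equals the extension given by Theorem \ref{half} on $Z_0$ and satisfies $|f-v|\le\delta_O$ on $O\setminus\overline Z_0$. The same holds for any finite number of lines, possibly zero, whose sets $Z_1$ are disjoint.
\end{proposition}

\begin{proof}
Take a Whitney family so fine that each $50Q$ is contained in $Z_1$ or disjoint from $\overline Z_0$. On the squares such that $50Q$ meets $\overline Z_0$, let $f$ be the extension of Theorem \ref{half} with parameter $c\varepsilon$. Color the other squares with a universal number of colors, so that the squares $10Q$ of any one color are disjoint. We treat the colors in turn and keep three properties.
\begin{itemize}
\item On each treated square, $f$ is an $N_n$-fold.
\item $f$ is $1$-Lipschitz on the union of any two treated squares that touch.
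\item $|f-v|\le\varepsilon_n\ell(Q)$ on the treated squares that touch or equal a colored square $Q$.
\end{itemize}
Initially they hold with $\varepsilon_0\lesssim\varepsilon$.

Let $Q$ have the current color and side $\ell$, and let $A$ be the union of the treated squares that touch it. The map $v$ is $(1-t)$-Lipschitz on $50Q$. Two squares of $A$ that do not touch are at distance at least $\ell/4$. Hence $f$ is $1$-Lipschitz on $A$, provided $\varepsilon_n\le t/8$.

Set $\rho:=\varepsilon_n\ell/t$. Prescribe the values of $f$ at the vertices of its affine pieces in $A$. Prescribe the values of $v$ on a $\rho$-net of $\{x\in Q:\dist(x,A)\ge\rho\}$. These data are $1$-Lipschitz, and their number is bounded in terms of $N_n$, $\varepsilon_n$ and $t$. The extension given by Lemma \ref{brehm} equals $f$ on $A$, and we use it on $Q$. Each point of $Q$ is within $2\rho$ of $A$ or of the net. So we may take $\varepsilon_{n+1}=C\varepsilon_n/t$. It suffices to choose $\varepsilon$ so small that the last $\varepsilon_n$ is less than $t/8$.
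\end{proof}

\subsection{The energy of a folding}

\noindent For a map $f$ of the plane into $\R^3$, define
$$\osc f(x):=\min_G\int_{B(x,1)}|\nabla f-G|^2,$$
where $G$ ranges over the linear isometries of the plane into $\R^3$. A sharp crease contributes a constant per unit length to $\int\osc f$. We reduce this cost by rounding the creases without changing lengths, as in \cite{CMa}. We need a weaker bound than theirs, but one that is uniform when creases are close and almost parallel.

\begin{proposition}\label{smooth}
Let $F$ be a folding of order $N$ of an open set $U\neq\R^2$, and let $A\subset U$ be bounded and measurable. Let $U^*$ be the set of points $x$ such that $F$ is not affine on $B(x,\delta_U(x)/2)$, and $A^*$ the set of those $x\in U^*$ for which this disc meets $A$. There is a map $\zeta$, vanishing outside $U^*$, with $|\nabla\zeta|\lesssim1$, $|\zeta|\lesssim\delta_U^{1/11}$ and
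$$\int_{A\cap\{\delta_U>2\}}\osc(F+\zeta)\,dx\lesssim\int_{A^*}(1+\delta_U)^{-12/11}\,dx .$$
The constants depend only on $N$.
\end{proposition}

\begin{proof}
{\bf Step 1. }Let $c$ be a planar polygon of unit speed with at most $N$ corners, and let $M\ge1$. We claim that there is a curve $\tilde c$ of unit speed, with $|\tilde c''|\lesssim1/M$, which equals $c$ at parameter distance more than $2M$ from the corners.

Let $(a,b)$ be a component of the $2M$-neighborhood of the corners. On $[a+M,b-M]$, replace $c$ by two equal segments with the same endpoints and the same total length. Three corners remain, and each has straight sides of length at least $M$.

At such a corner the angle of the tangent jumps from $-\beta$ to $\beta$, with $0\le\beta\le\pi/2$. After scaling, it is enough to find an odd, uniformly Lipschitz angle $\phi$ on $[-1,1]$ with $\phi(1)=\beta$ and $\int_0^1\cos\phi=\cos\beta$. For $\phi(s)=\beta s$ the integral is at least $\cos\beta$. For the piecewise linear function with values $0,2\beta,2\beta,\beta$ at $0,\frac14,\frac34,1$, it is at most $\frac14+\frac12\cos2\beta+\frac14\cos\beta\le\cos\beta$. A convex combination of the two does the job.\\

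{\bf Step 2. }Let $S$ be a square of side $M^3$, with $M$ large. Suppose that $F$ is an $N$-fold on $4S$, and that the lines meeting $4S$ make angles at most $M^{-4}$ with one another. Take the origin at the center of $S$ and the $x_1$-axis parallel to one of the lines.

Across each line, $\partial_1F$ jumps by $O(M^{-4})$. So $\partial_1F=e+O(M^{-4})$ for a fixed unit vector $e$. Outside at most $N$ horizontal strips of width $O(1/M)$, we have $\nabla F(x_1,x_2)=\nabla F(0,x_2)$ in $S$. Let $c$ be a polygon in $e^\perp$ whose derivative is the normalized projection of $\partial_2F(0,\cdot)$. Then
$$\int_S|\nabla F-(e|c')|^2\lesssim M^2 .$$
Set $\zeta:=\varphi\,(\tilde c-c)(x_2)$ in $S$. Here $\varphi$ vanishes on $\partial S$, equals $1$ at distance $M$ from $\partial S$, and satisfies $|\nabla\varphi|\lesssim1/M$. Then $|\zeta|\lesssim M$, $|\nabla\zeta|\lesssim1$, and $\zeta$ vanishes at distance more than $CM$ from the lines. Since $\int_S|\tilde c''|^2\lesssim M^2$, the integral of $\osc(F+\zeta)$ over $\{x\in S:\dist(x,\partial S)>M+1\}$ is at most $CM^2$.\\

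{\bf Step 3. }Attach to each Whitney square $Q$ at most $N$ lines that describe $F$ on $3Q$, and none if $F$ is affine there. Choose $\vartheta\in[1,2]$. For each large $k$, let $M:=2^{k/11}$ and choose a grid of side $M^3$. Keep the squares $S$ of this grid that lie in $\{\vartheta2^k<\delta_U<\vartheta2^{k+1}\}$, and attribute each of them to a Whitney square that it meets. Define $\zeta$ by Step 2 where that step applies, and $\zeta:=0$ elsewhere.

The function $\osc(F+\zeta)$ is bounded, and vanishes at distance more than $CM$ from the lines. Consider a square $Q$ that carries lines and has side $\ell\approx M^{11}$. It gives rise to three contributions.
\begin{itemize}
\item The inner parts of the squares $S$ treated in Step 2 contribute at most $C(\ell/M^3)M^2$.
\item Two lines making an angle larger than $M^{-4}$ both meet $4S$ for at most $CM^4$ squares $S$. The total area of these squares is at most $CM^{10}$.
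\item The points within $CM$ of the lines fill an area at most $C\ell M$. Let $\vartheta$ and the origins of the grids be uniformly distributed. A given point is then within $M+1$ of the grid, or in no kept square, with probability at most $C(M^{-2}+M^3/\ell)$.
\end{itemize}
The mean total contribution of $Q$ is thus at most $C\ell^{10/11}$. We sum over those $Q$ such that $3Q$ meets $A$, which lie in $A^*$, and choose $\vartheta$ and the grids accordingly. The region where $\delta_U$ is bounded is estimated by its area.
\end{proof}

We finally pass from surfaces to films. Write $\osc_i$ for $\osc$ computed with $g_i$. A linear $g_i$-isometry $G$ has a unique completion $(G|\beta_i(G))\in K_i$. Extend $\beta_i$ to a bounded Lipschitz function on $\R^{3\times2}$. Let $\varrho$ be a radial mollifier supported in all the unit discs of the $g_i$. Given $f$ and a phase map $\chi$, set
$$\mathcal T(f,\chi):=\varrho*f+x_3\,\varrho*\big(\beta_\chi(\nabla f)\big).$$
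If $\chi=i$ on the support of $\varrho(x_\alpha-\cdot)$, comparison with the optimal $G$ gives
\begin{equation}\label{thick}
\dist^2(\nabla\mathcal T,K_i)+|\nabla^2\mathcal T|^2\lesssim\osc_if(x_\alpha).
\end{equation}
At any point, the left-hand side is at most $C(1+\varrho*|\nabla f|^2)$, up to replacing $\varrho$ by a slightly wider kernel.

\begin{rmk}\label{finite}{\rm
Let $|a|=r\le\min\{|\tau|_i,|\tau|_j\}$. The curve $s\tau\mapsto sa$, continued by constants for $|s|\ge1$, is $1$-Lipschitz for both $g_i$ and $g_j$. Extend it to the two half-planes by Theorem \ref{half}, and call the result $f$. Apply Proposition \ref{smooth} and $\mathcal T$ to $f(h\,\cdot)/h$. By \eqref{undo} and \eqref{thick}, the resulting films have bounded energy in $Q_\nu$, and they converge to $(f,\chi^{ij}_\nu)$. Hence $\kappa_{ij}\le C$.}
\end{rmk}

\section{The upper bound}

\subsection{A truncation argument}

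\noindent We first reduce to polygonal partitions and strictly short maps. The geometric part of the next lemma is standard; compare \cite{BCG}.

\begin{lemma}\label{dens}
Let $(u,\chi)$ be admissible, let $0<t<1/4$, and let $\eta>0$ be small. There are a domain $\omega'\supset\supset\omega$, a polygonal partition $\chi^*$ of $\omega'$, a Lipschitz map $V$ on $\omega'$, and finitely many disjoint closed segments $S_l\subset\omega$ with the following properties.
\begin{itemize}
\item[(a)] $|\nabla V\xi|\le(1-t)|\xi|_{\chi^*}$, $\|V-u\|_{L^\infty(\omega)}\lesssim t$ and $\|\chi^*-\chi\|_{L^1(\omega)}\le\eta$.
\item[(b)] Near $S_l$, $\chi^*$ is a translate of some $\chi^{i_lj_l}_{\nu_l}$. On each side of $S_l$, and near it, $V$ is constant along the normals to $S_l$ for the metric of that side. Near each endpoint of $S_l$, $V$ is constant.
\item[(c)] $V$ is $(1-t)r_l$-Lipschitz on $S_l$, for numbers $r_l$ such that
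$$\sum_l\kappa_{i_lj_l}(\nu_l,r_l)\Hc(S_l)\le E_0(u,\chi)+\eta .$$
\item[(d)] $\Hc(J_{\chi^*}\setminus\bigcup_lS_l)\le\eta$ and $\sum_l\Hc(S_l)\le\Hc(J_\chi)+\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Constants may depend on $\omega$, $u$ and $\chi$, and we prove the statement with $C\eta$ in place of $\eta$.

Almost every $x_0\in J_\chi$ has the following properties. In $B(x_0,\rho)$, $J_\chi$ coincides up to a length $o(\rho)$ with a $C^1$ graph tangent to it at $x_0$. The point $x_0$ is a Lebesgue point of $\chi^\pm$, of $\nu_\chi$ and of the integrand of $E_0$. It is a point of density one in $J_\chi$ of the set $\{|\partial_\tau u|\le(1+\eta)|\partial_\tau u(x_0)|\}$; this includes the case $\partial_\tau u(x_0)=0$.

Cover $J_\chi$, up to a length $\eta$, by finitely many small disjoint discs $B_l\subset\subset\omega$ centered at such points. Let $i_l,j_l,\nu_l,r_l$ be the values of $\chi^\pm,\nu_\chi,|\partial_\tau u|$ at the centers. There is a diffeomorphism $\Phi:\omega'\to\omega$, $\eta$-close to the identity in $C^1$, which maps the tangent diameter of each $(1-\eta)B_l$ into the corresponding graph. It is a vertical displacement with a cut-off in $B_l$. Near $\partial\omega$ it is the flow, for a short time, of a transversal inward field.

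Let $u':=u\circ\Phi$ and $\chi':=\chi\circ\Phi$. Let $S_l$ be the tangent diameter of $(1-3\eta)B_l$. In a slightly larger disc, chosen by averaging so that the traces are close, replace $\chi'$ by the corresponding translate of $\chi^{i_lj_l}_{\nu_l}$. The jump set outside the $S_l$ now has length at most $C\eta$. Mollification and the coarea formula, applied phase by phase, make it polygonal without changing the partition near the $S_l$. We obtain $\chi^*$ satisfying (d), the inequality in (c), and $\|\chi^*-\chi'\|_{BV}\lesssim\eta$.

The set $\{\chi^*\ne\chi'\}$ has perimeter at most $C\eta$. Being planar, it is covered, up to a null set, by countably many discs whose radii sum to at most $C\eta$. Add further discs, with the same bound, which cover the endpoints of the $S_l$ and the sets $\{x\in S_l:|\partial_\tau u'|>(1+\eta)^2r_l\}$. The values of the $k$-th component of $u'$ on all these discs lie in a union $N_k$ of intervals with $|N_k|\lesssim\eta$. Define
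$$\Pi_k(z):=\int_0^{z_k}1_{\R\setminus N_k}(s)\,ds,\qquad k=1,2,3 .$$
The map $\Pi$ is $1$-Lipschitz and $|\Pi-{\rm id}|\lesssim\eta$. The map $u'':=\Pi\circ u'$ is locally constant on the discs. Hence $|\nabla u''\xi|\le(1+C\eta)|\xi|_{\chi^*}$, and $u''$ is $(1+\eta)^2r_l$-Lipschitz on $S_l$.

On each side of $S_l$, use coordinates that are orthonormal for the metric of that side, with $x_2>0$. Compose $u''$ on the right with $x\mapsto(x_1,x_2-\varphi(x_1)p(x_2))$. Here $\varphi$ is a cut-off in $S_l$, equal to $1$ except where $u''$ is constant near the endpoints. The function $p$ equals $x_2$ on $[0,\rho]$, decreases linearly to $0$ at $\sqrt\rho$, and vanishes afterwards. The Lipschitz constant of this map tends to $1$ as $\rho\to0$. Multiplying the result by $1-2t$ gives $V$.
\end{proof}

\subsection{Selection of a slice}

\noindent Fix $i,j,\nu,r$ and write $\kappa:=\kappa_{ij}(\nu,r)$. One of the two directions in (H3) makes with $\tau$ an angle bounded from below independently of $\tau$. Let $e$ have this direction, with $e\cdot\nu=1$. The linear forms $g_k(\cdot,e)$ are positive multiples of one another. Let $*$ be an index for which $|e|_*$ is maximal. We consider \emph{cells}
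$$P:=\{s\tau+s'e:\ 0<s<\lambda,\ |s'|<b\}.$$
The \emph{top} and the \emph{bottom} of $P$ are its sides $s'=b$ and $s'=-b$. The two other sides are \emph{lateral}.

\begin{lemma}\label{cell}
Fix $R\ge1$ and a small $\theta>0$. Along a sequence $L\to\infty$, there are cells with $L/4\le\lambda\le L/2$ and $\theta L\le b\le2\theta L$, smooth films $y$ on $\overline P\times\overline I$, and Lipschitz maps $z:\overline P\to\R^3$, such that the following holds for $f:=\int_Iy\,dx_3+z$.
\begin{itemize}
\item[(a)] $\F(y;P)\le\kappa\lambda+o(L)$ and $\int_P|\nabla z|^2=o(L)$. The $R$-neighborhood of the lateral sides carries an energy $o(L)$.
\item[(b)] $f$ is $1$-Lipschitz on the top for $g_i$, on the bottom for $g_j$, and on the lateral sides for $g_*$. Moreover $|f(\lambda\tau)-f(0)|\ge(r-o(1))\lambda$.
\item[(c)] In the $R$-neighborhood of the top, the energy and the integral of $\dist^2(\nabla y,K_i)$ are $o(1)$, and the integral of $|\nabla z|^2$ is $O(1)$. The same holds at the bottom with $K_j$.
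\end{itemize}
\end{lemma}

\begin{proof}
Constants may depend on $R$ and $\theta$. Take a smooth optimal sequence for $\kappa$ and undo the scaling. This gives films $y$ on $LQ_\nu$, where $L=1/h_k$. By \eqref{equi}, for each $\rho>0$ the energy outside $\{|s'|<\rho L\}$ is $o(L)$.

By averaging, we find $b$ such that the two bands of width $CR$ around $\{s'=\pm b,\ |s|<L/3\}$ carry an energy $o(1)$. We may also require that the integral of $\dist^2(\nabla y,K_i)$ on the upper band be $o(L)$. Apply \eqref{rig} to a chain of overlapping boxes of fixed size along this band. The optimal matrices all lie in the same well, which must be $K_i$. So $\int\dist^2(\nabla y,K_i)=o(1)$ on the band. After moving $b$ by less than $1$, the same holds for the integral on $\{s'=b\}\times I$. We argue simultaneously for the lower band.

Let $d(x_\alpha):=\|\dist(\nabla y(x_\alpha,\cdot),K)\|_{L^2(I)}$. The Cauchy--Schwarz inequality, inside and outside $\{|s'|<\rho L\}$, gives $\int d=o(L^{3/2})$. A second averaging then yields lateral sides $\{s=s_\pm\}$, with $\pm s_\pm\in(L/8,L/4)$, on which $\int d^2=O(1)$ and $\int d=o(\sqrt L)$. After a translation, these four lines bound $P$. The assertions on $y$ in (a) follow from \eqref{equi}.

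Parametrize $\partial P$ by arc length, measured with the metrics in (b). Let $\bar y:=\int_Iy\,dx_3$. Let $p$ be the projection of its tangential derivative $\bar y'$ onto the unit ball. By our choices,
$$\int_{\partial P}|\bar y'-p|=o(\sqrt L),\qquad\int_{\partial P}|\bar y'-p|^2=O(1).$$
The mean $\bar p$ of $p$ is therefore $o(L^{-1/2})$. So $(p-\bar p)/(1+|\bar p|)$ is the derivative of a closed $1$-Lipschitz curve $\bar y+\psi$, with $\|\psi\|_\infty=o(\sqrt L)$ and $\int|\psi'|^2=O(1)$.

Let $\varpi$ be the radial projection onto $\partial P$ from the center of $P$. Set
$$L':=(1+\|\psi\|_\infty)\sqrt L=o(L),\qquad z:=(1-\delta_P/L')^+\,\psi\circ\varpi .$$
Then $\int_P|\nabla z|^2\lesssim L'+L\|\psi\|^2_\infty/L'=o(L)$. The integral over the $R$-neighborhood of $\partial P$ is $O(1)$.

Finally, the maps $f(L\,\cdot)/L$ are bounded in $H^1$, and they converge in $L^2$ to the limit of the optimal sequence. Their traces converge in $L^2$ and are equi-Lipschitz, so they converge uniformly. This gives the last assertion of (b).
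\end{proof}

\subsection{Periodic extension}

\noindent We now construct recovery sequences. Fix an admissible pair and $t$. From now on, constants may depend on $t$, but not on the parameters $\Lambda,\eta,w,\theta,L$. These are chosen in this order: $\Lambda$ large depending only on $t$, then $\eta$ small, $w$ large, $\theta$ small and $L$ large. We let $h\to0$ last.

Apply Lemma \ref{dens}, and dilate $\omega'$, $\chi^*$ and $V$ by the factor $1/h$, keeping their names. We describe the construction near one segment $S=S_l$ and drop the index $l$. We use the cell of Lemma \ref{cell} with $R=Cw^3$.\\

\noindent{\bf The row. }Place copies of $P$ along $S$, separated by parallelograms of length $\Lambda b$. Put one more such parallelogram at each end. The row starts and stops inside the two regions where $V$ is constant, at a distance of order $1/h$ from their boundaries and from the endpoints of $S$. We arrange that the uncovered parts of all the segments have total length at most $\eta/h$.

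On the top of each separating parallelogram, add the triangle with sides parallel to $e/|e|_i\pm\tau/|\tau|_i$. On its bottom, add the triangle with sides parallel to $-e/|e|_j\pm\tau/|\tau|_j$. We call the resulting convex hexagon a \emph{gap}. The base angles of the upper triangle are acute for $g_i$, and those of the lower one for $g_j$. The sides of the triangles make with the prolongations of the lateral sides angles that are acute for $g_i$ or $g_j$, hence for $g_*$. This is the only use of (H3). All these angles stay away from $0$ and $\pi/2$, uniformly in $\nu$.

Let $a:=f(\lambda\tau)-f(0)$. By Lemmas \ref{dens}(c) and \ref{cell}(b), $V$ varies by at most $|a|$ over one period $\lambda+\Lambda b$. Let $x^n\in S$ be the point where the $n$-th cell begins. Set $z^0:=V(x^0)$, and obtain $z^{n+1}$ from $z^n$ by a step of length $|a|$ towards $V(x^{n+1})$. By induction,
$$|z^n-V(x^n)|\le|a|\lesssim L .$$
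On the $n$-th cell, use the copy of $(y,z,f)$ moved by a rigid motion that sends $f(0)$ and $f(\lambda\tau)$ to $z^n$ and $z^{n+1}$. The traces on the two lateral sides of a gap then lie within $Cb$ of the same point $z^n$. On the outer lateral sides of the two terminal gaps, we prescribe the first and the last point $z^n$ as constant values.

Let $\gamma^+$ be the curve, on the line containing the tops, that equals $f$ on each top and is affine across each inner gap. At the two ends it reaches these constant values in the middle of the terminal gap, affinely, and then stays constant. It is $1$-Lipschitz for $g_i$, and $C/\Lambda$-Lipschitz outside the tops. Let $\pi^+$ be the $g_i$-orthogonal projection onto this line. Define $\gamma^-$ and $\pi^-$ in the same way for the bottoms.\\

\noindent{\bf Filling the phases. }Let $\mathcal D$ be the union of the parts of $J_{\chi^*}$ outside the rows and of a finite $\eta/h$-net of $\omega'$ that avoids the segments. The net is the dilate of a fixed finite set. Let $O_k$ be the interior of $\{\chi^*=k\}$, with the closed cells, the closed gaps and $\mathcal D$ removed.

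Set $H:=\Lambda L$. Let $\varphi$ be a cut-off equal to $1$ within distance $cH$ of the row and to $0$ beyond $2cH$, for a small $c>0$. On the upper and lower sides of $S$, define
$$v:=V+\varphi\,(\gamma^\pm\circ\pi^\pm-V).$$
Far from the rows, $v:=V$. The two definitions agree on $S\cap\mathcal D$. On the support of $\varphi$ we have $|\gamma^\pm\circ\pi^\pm-V|\lesssim L$, by Lemma \ref{dens}(b).

We apply Proposition \ref{dir} to $O_i$, with $\Sigma$ the union of the tops. The base angles of the triangles are acute, so we can fix $1<\alpha_0<\alpha_1$ such that $\delta_{O_i}\gtrsim x_2$ on $Z_1$. Near the row, the set $O_i\setminus\overline Z_0$ consists of three kinds of regions.
\begin{itemize}
\item In the pockets above the inner gaps, $\varphi=1$ and $v$ is $C/\Lambda$-Lipschitz.
\item Above the height $H$, $v=V$.
\item Beyond the first and the last cell, $V$ is constant on the support of $\varphi$, and $|\nabla v|\lesssim1/\Lambda$ there.
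\end{itemize}
So $v$ is locally $(1-t)$-Lipschitz. In $Z_1$, $v$ differs from $\gamma^+\circ\pi^+$ only where $\delta_{O_i}\gtrsim H$, and by at most $CL\lesssim\delta_{O_i}/\Lambda$. For $\Lambda$ large, the proposition applies to each $O_k$, with all the adjacent rows at once. It gives foldings whose traces are $\gamma^\pm$ on the tops and bottoms, and $v$ elsewhere.\\

\noindent{\bf Filling the gaps. }In a gap $G$ we use the metric $g_*$. We apply Proposition \ref{dir} with the two lateral sides, their curves being continued by constants, and with $H':=\sqrt\Lambda\,b$. By the angle condition, $Z_1\subset G$ and $\delta_G\gtrsim x_2$ on $Z_1$, for suitable $\alpha_0,\alpha_1$.

On the upper and on the lower boundary of $G$, the data $\gamma^\pm\circ\pi^\pm$ are $C/\Lambda$-Lipschitz, and they lie within $Cb$ of $z^n$. In $G\setminus\overline Z_0$, a path from one of these boundaries to the other must cross the segment that joins the midpoints of the far sides of the two sets $Z_0$. As $G$ is convex, this segment is at distance at least $cH'$ from $\partial G$. So the data are $C\Lambda^{-1/2}$-Lipschitz for the intrinsic distance of $G\setminus\overline Z_0$. Extend them componentwise to a map $v_G$ with the same bound and with values within $Cb$ of $z^n$.

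Consider a point of $Z_1\setminus\overline Z_0$. If its height is at most $H'$, it is joined to the nearest corner by a segment of length at most $C\delta_G$ outside $Z_0$, and the lateral curve takes at its projection the value it has at that corner. If its height is larger, then $b\lesssim\Lambda^{-1/2}\delta_G$. In both cases $v_G$ differs from the projected lateral curve by at most $C\Lambda^{-1/2}\delta_G$. So the proposition applies.

All the traces match. We have thus extended $f$ from the cells to a Lipschitz map on $\omega'$, still denoted by $f$. It is a folding in each $O_k$ and in each gap, of an order that depends only on $t$.\\

\noindent{\bf Sewing the tops and bottoms. }As it stands, $f$ would cost a constant per unit length along the tops and bottoms. We remove this cost. Let $w$ be as in Theorem \ref{half}, and divide each top into blocks of $g_i$-length $T:=w^3$. Use $g_i$-orthonormal coordinates in which a block is $(0,T)\times\{0\}$ and the cell lies below it.

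By \eqref{rig} and Lemma \ref{cell}(c), each block has an affine isometry $\ell$ such that the quantities $\|f-\ell\|^2_{H^1((0,T)\times(-w,0))}$ sum to $O(1)$ over the blocks of one cell. Call a block \emph{good} if this quantity is at most $L^{-1/2}$ and the rectangle lies in the cell. All but $O(\sqrt L)$ blocks are good.

On a good block, $\gamma^+-\ell(\cdot,0)$ tends to $0$ in $L^2$ as $L\to\infty$. It tends to $0$ uniformly as well, since both curves are $1$-Lipschitz. As $\ell(\cdot,0)$ is straight and has unit speed, the convergence also holds in $H^1$. By Theorem \ref{half}(ii), $f(\cdot,w)$ has at most $7$ corners over the block. By (i), the data $\ell$ on $[0,T]\times\{0\}$ and $f$ on $[0,T]\times\{w\}$ are together $1$-Lipschitz for $L$ large.

Lemma \ref{brehm} extends these data to a map $F$ on $[0,T]\times[0,w]$ with a universally bounded number of creases. Set $F:=\ell$ for $-w<x_2<0$. On $[0,T]\times[0,w]$, replace $f$ by
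$$\tilde f:=f+\phi(x_1)\big[F-f+(1-x_2/w)(\gamma^+-\ell(\cdot,0))\big],$$
where $\phi(x_1):=\min\{1,x_1/w,(T-x_1)/w\}$. The bracket is $O(w)$ and vanishes at $x_2=0$ and at $x_2=w$. So $\tilde f$ is continuous, and $|\nabla\tilde f|\lesssim1$ on this rectangle. We do the same on the bottoms, and set $\tilde f:=f$ elsewhere.

Let $U_k$ be obtained from $O_k$ as follows. For each adjacent good block, add the rectangle $(w,T-w)\times(-w,w)$ and remove the squares $[0,w]^2$ and $[T-w,T]\times[0,w]$. Set $F:=f$ on $U_k$ outside these rectangles. There we have $\delta_{U_k}\le2\delta_{O_k}$. Hence $F$ is a folding of $U_k$, of an order that depends only on $t$. Moreover,
\begin{equation}\label{err}
\int_{U_k}|\nabla\tilde f-\nabla F|^2=o(L)\quad\text{per cell.}
\end{equation}

\subsection{Energy estimates}

\noindent Apply Proposition \ref{smooth} to $F$ in each $U_k$ and to $f$ in each gap, with $A$ the part of the set that lies in $\omega/h$. Let $\hat f$ be the sum of $\tilde f$ and of all the corrections $\zeta$. Let $\hat\chi:=*$ in the gaps and $\hat\chi:=\chi^*$ elsewhere. Let $\psi$ be a smooth cut-off, equal to $0$ outside the cells and within distance $Cw$ of their boundaries, and to $1$ in the cells beyond distance $2Cw$. The constant is so large that $\hat f=f$ near the support of $\psi$. Our film is
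$$y_h:=\psi\,(y+\varrho*z)+(1-\psi)\,\mathcal T(\hat f,\hat\chi).$$

\begin{lemma}\label{energy}
If $w$, $\theta$ and $L$ are chosen as above, then
$$\limsup_{h\to0}h\,\F(y_h;\omega/h)\le E_0(u,\chi)+C\eta,$$
where $C$ depends on $t$ and on $(u,\chi)$, but not on $\eta$.
\end{lemma}

\begin{proof}
We first list the contributions of one period of a row.

\emph{The interior of the cell.} Since $\sqrt W$ is Lipschitz, Lemma \ref{cell}(a) shows that $\{\psi=1\}$ contributes at most $\kappa\lambda+o(L)$.

\emph{The exceptional set.} Consider the points within distance $Cw$ of the boundary of the gap, or of the parts of the top and bottom not covered by the added rectangles. Their area is at most $C(w\Lambda b+Lw^2/T)+o(L)$. The energy density there is bounded by a constant, plus local averages of $|\nabla z|^2$ and of the energy density of $y$. By Lemma \ref{cell}, these points contribute at most $C(w\Lambda\theta+1/w)L+o(L)$.

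\emph{The collar.} Consider the remaining points of the cell where $\psi<1$ and which are not at distance more than $2$ inside some $U_k$. Near them $\hat f=f$, since $\zeta$ vanishes near the lower sides of the rectangles. By \eqref{rig} and Poincar\'e's inequality, $y+\varrho*z$ and $\mathcal T$ are locally close to the same affine map, with gradient in $K_i$ or $K_j$. The distance is taken in $H^1$, or in $H^2$ if $\sigma>0$. Its square is controlled by the local energy of $y$ and the local integral of $|\nabla z|^2$. By Lemma \ref{cell}(c), the contribution is $o(L)$.

\emph{The folded regions.} At the other points we use \eqref{thick}, \eqref{err} and Proposition \ref{smooth}. We must integrate $(1+\delta)^{-12/11}$ over the points near which the folding is not affine, where $\delta$ is the distance to the boundary of $U_k$ or of the gap. We bound this function by the sum of the corresponding functions for the various parts of the boundary.

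The points within distance $C\Lambda b$ of a gap receive from its boundary a total of at most $C\Lambda b$. The points within distance $Cw$ of the uncovered parts of the top and bottom are bounded by their area, as above. A relevant point is always at distance at least $cw$ from the lower sides of the rectangles, since $F$ is affine below the block. In all the remaining cases, the distance to the part of the boundary created by the row is at least $c(w+\dist(\cdot,S))$. Now
$$\int_{\omega/h}(w+\dist(x,S))^{-12/11}\,dx\lesssim w^{-1/11}\Hc(S)+O(h^{-10/11}).$$
In the same way, the set $\mathcal D$ and the points at bounded distance from it contribute at most $C\eta/h+o(1/h)$. The boundary of $\omega'$ is at distance of order $1/h$ from $\omega/h$ and contributes $o(1/h)$.

Each period has length at least $\lambda\ge L/4$. Returning to the undilated segments, we obtain
$$\limsup_{h\to0}h\,\F(y_h;\omega/h)\le\sum_l\big[\kappa_{i_lj_l}(\nu_l,r_l)+C(w^{-1/11}+w\Lambda\theta)+o(1)\big]\Hc(S_l)+C\eta,$$
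where $o(1)\to0$ as $L\to\infty$. We conclude by Lemma \ref{dens}(c) and (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the second assertion remains. Let $u_h(x):=h\,y_h(x_\alpha/h,x_3)$. Outside a neighborhood of the rows of width independent of $h$, Proposition \ref{dir} and the net in $\mathcal D$ give $|f-V|\le\delta_{O_k}\lesssim\eta/h$. After scaling back, this neighborhood and the corrections $\zeta$ are negligible in $L^2$. Hence
$$\limsup_{h\to0}\|u_h-u\|_{L^2(\Omega)}\le C_0(t+\eta),$$
with $C_0$ independent of $t$ and $\eta$. The estimates of Lemma \ref{energy} also bound the integral of $\dist^2(\nabla y_h,K_{\hat\chi})$ outside the cells by $O(1/h)$. So the index of the well closest to $\nabla_hu_h$ converges to $\chi^*$.

We let $\eta\to0$ and then $t\to0$. A diagonal argument gives $u_h\to(u,\chi)$ with $\limsup E_h(u_h)\le E_0(u,\chi)$. Lemma \ref{lower} turns this into an equality.
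\end{proof}

\end{document}
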